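# Rigidity of one-cut and multi-cut β-ensembles up to a tight error

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β>0 and every regular analytic potential, with any number of cuts, we show that the largest deviation of a particle from its classical location, measured in local spacings, is $\frac1\pi\sqrt{2/\beta}\,(\log N-\frac34\log\log N)$ plus a tight random variable. We also prove rigidity on the scale $(\log N)^2$ for every locally Hölder confining potential, with no assumption on the equilibrium measure.

## 1. Introduction

Fix β>0 and a locally Hölder function $V$ with $\liminf_{|x|\to\infty}V(x)/\log|x|>2$. Let $\lambda_1<\dots<\lambda_N$ have density proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\, e^{-\frac{\beta N}2\sum_i V(\lambda_i)}.$$
Let μ be the equilibrium measure, σ its support and $F$ its distribution function. For a constant $c_V$, the function
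$$\zeta(x)=\tfrac12V(x)-\int\log|x-y|\,d\mu(y)-c_V$$
is nonnegative and vanishes on σ. Put $\gamma_k=\inf\{x:F(x)=k/N\}$ and
$$\mathcal D(x)=NF(x)-\#\{i:\lambda_i\le x\},\qquad D_k=NF(\lambda_k)-k,\qquad \operatorname{Fl}(f)=\sum_i f(\lambda_i)-N\int f\,d\mu .$$

We call $V$ *regular* if:

- $V$ is real analytic and ζ>0 off σ;
- $\sigma=\bigcup_{i=1}^q[E_{2i-1},E_{2i}]$ with edges $E_1<\dots<E_{2q}$;
- the density ρ of μ is $\prod_j|x-E_j|^{1/2}$ times a positive analytic function on σ.

This is the hypothesis of Li [Li], without its lower bound on $V''$. In this case put $N_0=0$, $N_i=NF(E_{2i})$ and $\hat k=\min_{0\le i\le q}|k-N_i|$.

### Previous results

For regular one-cut potentials, Bourgade, Erdős and Yau [BEY] proved $|\lambda_k-\gamma_k|\le N^{\varepsilon}N^{-2/3}(1+\hat k)^{-1/3}$ with overwhelming probability. Li [Li] extended this to several cuts, in the bulk and near the two extreme edges.

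For one cut, Bourgade, Mody and Pain [BMP] replaced $N^\varepsilon$ by $C\log N$ when $\hat k\gg\log N$. The leading constant $\frac1\pi\sqrt{2/\beta}$ for one cut was found by Claeys, Fahs, Lambert and Webb [CFLW] for β=2, and by Bourgade, Lopatto and Zeitouni [BLZ] for all β in the bulk.

For several cuts and β=2, Charlier, Fahs, Webb and Wong [CFWW] proved logarithmic upper bounds in the bulk, which they expected to be optimal. Peilen [P] proved bulk local laws for non-analytic potentials.

For the *circular* ensemble, Chhaibi, Madaule and Najnudel [CMN] obtained the second-order term and tightness predicted by Fyodorov, Hiary and Keating. On the line, [BLZ] records that only the first order is established, even for the Gaussian ensembles.

### New results

Write $O_{\mathbb P}(1)$ for a tight sequence, and set
$$m_N=\frac1\pi\sqrt{\frac2\beta}\Big(\log N-\frac34\log\log N\Big),$$
$$\mathcal K_N=\{1\le k\le N:\ |k-N_i|\ge\sqrt{\log N}\ \text{ for }1\le i\le q-1\}.$$

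**Theorem 1.** *Let $V$ be regular, with any $q\ge1$, and let β>0. For each choice of sign,*
$$\sup_{x\in\mathbb R}\ \pm\mathcal D(x)=m_N+O_{\mathbb P}(1).\tag{1}$$
*Moreover, for fixed $0\le a<b\le1$,*
$$\max_{k\in\mathcal K_N\cap[aN,bN]}\ \pm N\rho(\gamma_k)(\lambda_k-\gamma_k)=m_N+O_{\mathbb P}(1).\tag{2}$$

To my knowledge, the second-order term and the tightness are new even for the GUE, and for $q\ge2$ so is the first-order limit. Statement (1) includes all edges and gaps. Some indices must be excluded in (2), because particles at inner edges jump between cuts with positive probability [Be]. We do not prove convergence in law.

**Theorem 2.** *Let $V$ be locally Hölder with the growth above, and not necessarily regular. There are $C,c>0$ such that, for large $N$ and $C\log N\le t\le N$, with probability at least $1-e^{-ct}$,*
$$\sup_x|\mathcal D(x)|\le Ct\log N\qquad\text{and}\qquad\max_j\zeta(\lambda_j)\le 2t/N .$$

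For regular $V$, the choice $t=N^{\varepsilon/2}$ recovers Li's theorem, including its probability bound.

### Quoted results

**(I1)** ([S, Theorem 2]; see also [Li, §5].) Let $V$ be regular. If $f$ is real, smooth, analytic near σ and supported in a small enough neighbourhood of σ, then $\limsup_N\mathbb E\, e^{\operatorname{Fl}(f)}<\infty$.

The ensemble $\mathrm{C\beta E}_L$ consists of $L$ points $z_k=e^{2\pi i y_k/L}$ on the unit circle, with density proportional to $\prod_{j<k}|z_j-z_k|^\beta$. With $\{\cdot\}$ the fractional part, put
$$h(y)=\sum_{k=1}^L\Big(\Big\{\frac{y-y_k}L\Big\}-\frac12\Big)=\frac1\pi\sum_{k=1}^L\operatorname{Im}\log\big(1-e^{2\pi i(y-y_k)/L}\big).$$

**(I2)** ([CMN, Theorem 1.2 and §2].) $\sup_y\pm h(y)=m_L+O_{\mathbb P}(1)$, and $\mathbb E\, e^{|h(y)|}\le CL^C$ for each $y$.

**(I3)** ([JM, Corollary 2(a)].) $\mathbb E|\sum_k z_k^m|^2\le Cm$ for $1\le m\le L/2$.

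### Method

The main new tool is Proposition 7. It compares the particles of two log-gases in a window of $n$ indices, with a tight error that is uniform over the middle half of the window. We freeze the exterior particles and overcome their force by moving the interior ones along an explicit supersolution of the half-Laplacian. A maximum principle then orders the two systems.

Several ingredients are borrowed. Conditioning on exterior particles comes from [BEY], and changes of variables from [S2, BFG]. Coupling through common Brownian motions is as in [BEYY], in the spirit of Holley's inequality. Section 2 combines the Lagrange polynomial idea used by Ameur [A] in the plane with a discrepancy argument of Erdős–Turán and Blatt type. Lemma 3 adapts the moment method of [BMP].

Throughout, $\|\cdot\|_p$ is the $L^p$ norm of a random variable, and $N$ and $n$ are large. Constants may depend on $V$, β and $p$.

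## 2. Proof of Theorem 2

**The potential.** Let $U(z)=\int\log|z-y|\,d\mu(y)$. Let $\alpha\in(0,1)$ be a Hölder exponent of $V$ on the 1-neighbourhood of σ.

Frostman's conditions [ST, Theorem I.1.3] give ζ≤0 on σ and ζ≥0 almost everywhere. Since $U(x)$ is the limit of its Poisson integral $U(x+i\eta)$, we have ζ≥0 everywhere. Thus $U=V/2-c_V$ on σ, and $U$ is continuous on ℂ by the continuity principle.

For real $|s|\le1$, the function $U(\cdot+s)-U$ is subharmonic off σ, vanishes at infinity, and is at most $C|s|^\alpha$ on σ. It therefore obeys this bound everywhere. Poisson's formula then shows that $U$ is α-Hölder on ℂ. Consequently
$$\mu([x-\eta,x+\eta])\le C\big(U(x+2i\eta)-U(x+i\eta)\big)\le C\eta^\alpha.\tag{3}$$
Put $\eta_0=N^{-1/\alpha}$.

**One particle given the others.** In this section label the particles in uniformly random order. Put
$$p_j(z)=\prod_{i\ne j}(z-\lambda_i),\qquad H_j=\log|p_j|-NU,\qquad H(z)=\sum_i\log|z-\lambda_i|-NU(z).$$
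By the maximum principle, $M_j=\sup_{\mathbb C}H_j$ and $M=\sup_{\mathbb C}H$ are attained on σ. Also $M\ge H(\infty)=0$.

If $H_j(w)\ge M_j-s$ with $s\ge0$, then $|p_j|\le Ce^s|p_j(w)|$ on the disc of radius $\eta_0$ about $w$. Cauchy's estimate gives
$$H_j(z)\ge H_j(w)-C\qquad\text{for }|z-w|\le c\eta_0e^{-s}.\tag{4}$$

Given the other particles, $\lambda_j$ has density $f_j=e^{\beta(H_j-N\zeta)}/Z_j$. Applying (4) at a maximum point of $H_j$ in σ gives $Z_j\ge c\eta_0e^{\beta M_j}$. For every ε>0,
$$\mathbb P\big(f_j(\lambda_j)\le\varepsilon/(1+\lambda_j^2)\big)\le\pi\varepsilon.$$
The growth of $V$ gives $\log(1+x^2)\le C+\beta N\zeta(x)/2$. Take $\varepsilon=e^{-\beta t/2}$ and a union bound over $j$. With probability at least $1-e^{-ct}$,
$$H_j(\lambda_j)\ge M_j+\tfrac12N\zeta(\lambda_j)-t\qquad\text{for all }j.\tag{5}$$

**Consequences of (5).** The rest of the proof is deterministic. Since $H_j\le M_j$, we get $\zeta(\lambda_j)\le2t/N$. In particular the particles lie in a fixed compact set, so $M\le M_j+C$.

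By (4) and (5), $H\ge M-Ct$ on each circle $|z-\lambda_j|=c\eta_0e^{-t}$. Outside the corresponding discs $H$ is superharmonic, including at infinity, so the same bound holds there. Evaluating at infinity gives $M\le Ct$. Hence $|H|\le Ct$ outside the discs.

Define
$$X(z)=\sum_i\frac1{z-\lambda_i}-N\int\frac{d\mu(y)}{z-y},\qquad \Sigma=\sigma\cup\{\lambda_1,\dots,\lambda_N\}.$$
Off Σ the function $H$ is harmonic and $|\nabla H|=|X|$. Therefore
$$|X(z)|\le Ct/\operatorname{dist}(z,\Sigma)\qquad\text{if }\operatorname{dist}(z,\Sigma)\ge2\eta_0.\tag{6}$$
Since $z^2X$ is analytic at infinity, also $|X(z)|\le Ct|z|^{-2}$ for $|z|\ge C$.

The Poisson extension of $\mathcal D$ to the upper half-plane is $\mathcal D(z)=\pi^{-1}\operatorname{Im}\operatorname{Fl}(\log(z-\cdot))$. It satisfies
$$|\nabla\mathcal D(z)|=|X(z)|/\pi.\tag{7}$$
Integrating down from infinity gives $|\mathcal D(x+2i\eta_0)|\le Ct\log N$ for all real $x$.

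Let $S=\sup_{\mathbb R}|\mathcal D|$. By (3), $\mathcal D(x')\le\mathcal D(x)+C$ for $0\le x'-x\le20\eta_0$. So one of $\pm\mathcal D$ is at least $S-C$ on some interval of length $20\eta_0$. Seen from height $2\eta_0$ above its midpoint, this interval has harmonic measure greater than $3/4$. Hence $S/2-C\le Ct\log N$. ∎

## 3. Averages of the counting function

From now on $V$ is regular. Let $\kappa(z)$ be the distance from $z$ to the set of edges, and put $\kappa_*=N^{-2/3}(\log N)^{10}$.

Let $\Omega_0$ be the event (5) with $t=(\log N)^2$. Its complement has probability $O(N^{-K})$ for every $K$. Regularity gives $\zeta(x)\ge c\min(1,\operatorname{dist}(x,\sigma)^{3/2})$, so on $\Omega_0$,
$$\sup|\mathcal D|\le C(\log N)^3,\qquad\max_j\operatorname{dist}(\lambda_j,\sigma)\le N^{-2/3}(\log N)^2.\tag{8}$$

Fix a small $r_0>0$, such that the complex $10r_0$-neighbourhood of σ has $q$ components and $V$ is analytic on it. Let φ be a smooth function on ℝ, equal to 1 within distance $6r_0$ of σ and to 0 beyond distance $7r_0$. By (I1) and the uniform boundedness principle,
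$$\|\operatorname{Fl}(\varphi f)\|_p\le C\sup|f|\tag{9}$$
for all bounded analytic $f$ on the $8r_0$-neighbourhood of σ.

**Lemma 3.** *Let $z=x+i\eta$ with η>0 and $\operatorname{dist}(z,\sigma)\le5r_0$. If $x\in\sigma$ or $\kappa(z)\ge\kappa_*$, then $\|X(z)\|_p\le C/\eta$ for each $p<\infty$.*

*Proof.* Put
$$g(z)=\int\frac{d\mu(y)}{z-y},\qquad f_z(y)=\frac{V'(z)-V'(y)}{z-y},\qquad \omega=2g-V'.$$
The equilibrium relation is $g^2-V'g+\int f_z\,d\mu=0$. Thus $\omega^2$ is analytic near σ, and it equals $-4\pi^2\rho^2$ on σ. It follows that $|\omega|\asymp\sqrt{\kappa(z)}$ and $|\operatorname{Im}g|\le C|\omega|$.

Write
$$G=\sum_i(z-\lambda_i)^{-1},\qquad Y=X+N\omega,\qquad P=XY,\qquad a=N|\omega|.$$
Then $|X|\le a+|P|^{1/2}$. Hence $|X+Y|$ and $|\operatorname{Im}G|=\eta\sum_i|z-\lambda_i|^{-2}$ are both at most $C(a+|P|^{1/2})$.

Let $p\ge1$ be an integer and $\Phi=\bar P|P|^{2p-2}$. Integrating by parts along the vector field $\sum_i\varphi(\lambda_i)(z-\lambda_i)^{-1}\partial_i$ gives
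$$\mathbb E\Big[\Phi\Big(P+N\operatorname{Fl}(\varphi f_z)+\big(\tfrac2\beta-1\big)\sum_i\frac1{(z-\lambda_i)^2}\Big)+\frac2\beta\sum_i\frac{\partial_i\Phi}{z-\lambda_i}\Big]=O(\eta^{-4p}).$$
The error comes from configurations with a particle at distance at least $6r_0$ from σ. These have probability at most $e^{-cN}$ by Theorem 2, and all terms are bounded by $(CN/\eta)^{4p}$.

We have $\partial_iP=(X+Y)(z-\lambda_i)^{-2}$. With $\Pi=\|P\|_{2p}$, Hölder's inequality and (9) give
$$\Pi^{2p}\le C\Pi^{2p-1}\Big(N+\frac{a+\Pi^{1/2}}\eta\Big)+C\Pi^{2p-2}\,\frac{a^2+\Pi}{\eta^2}+C\eta^{-4p}.$$
Since $N\le Ca/\eta$, this implies $\Pi\le C(a/\eta+\eta^{-2})$.

Next we bound $|Y|$ from below.

- If $x\in\sigma$, then $|\operatorname{Im}g|\ge\mu([x-\eta,x+\eta])/2\eta\ge c\sqrt{\kappa(z)}$. In $Y=G+Ng-NV'$, the first two terms have negative imaginary part and $\operatorname{Im}V'=O(\eta)$. So $|Y|\ge ca$ when $r_0$ is small.
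- If $x\notin\sigma$ and $\kappa(z)\ge\kappa_*$, then on $\Omega_0$, (6) and (8) give $|X|\le C(\log N)^2/\kappa(z)\le a/2$. So again $|Y|\ge ca$. The event $\Omega_0^c$ is negligible because $|X|\le2N/\eta$.

When $|Y|\ge ca$ we also have $|X|\le C|Y|$, and hence $|X|\le C\min(|P|/a,|P|^{1/2})$. Use the first bound if $a\eta\ge1$ and the second otherwise. ∎

**Lemma 4.** *Let $p<\infty$. For every interval $J\subset\sigma$,*
$$\Big\|\int_J\mathcal D\Big\|_p\le C|J|\log\Big(2+\frac{\max_J\kappa+\kappa_*}{|J|}\Big).\tag{10}$$
*For all $x\in\sigma$ and $y\in\mathbb R$,*
$$\Big\|\int_x^y\mathcal D\Big\|_p\le C\big(|y-x|+\kappa(x)+\kappa_*\big).\tag{11}$$

*Proof.* Suppose $\operatorname{dist}(x,\sigma)>N^{-2/3}(\log N)^2$. On $\Omega_0$ we have $\mathcal D(x)=-\operatorname{Fl}(\varphi f)$, where $f$ is 1 near the cuts to the left of $x$ and 0 near the others. So $\|\mathcal D(x)\|_p\le C$ for these $x$, by (9). For all other $x$, (8) gives $\|\mathcal D(x)\|_p\le C(\log N)^3$. It follows that (10) implies (11).

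Let $J=[x_1,x_2]$ have length $\ell\le r_0$. Assume that $J\subset\sigma$, or that $\kappa_*\le\operatorname{dist}(\cdot,\sigma)\le2r_0$ on $J$. Put $I(\eta)=\int_J\mathcal D(x+i\eta)\,dx$. By harmonicity and Taylor's formula,
$$I''(\eta)=\partial_x\mathcal D(x_1+i\eta)-\partial_x\mathcal D(x_2+i\eta),\qquad I(0)=I(\ell)-\ell I'(\ell)+\int_0^\ell\eta I''(\eta)\,d\eta.$$
Lemma 3 and (7) therefore give
$$\Big\|\frac1\ell\int_J\mathcal D-\mathcal D(x+i\ell)\Big\|_p\le C\qquad(x\in J).\tag{12}$$

Now let $x\in J\subset\sigma$. Let $E$ be the edge nearest to $x$, and put $r=\min(r_0,\kappa(x)+\kappa_*+\ell)$. Apply (12) to the interval outside σ at distance between $r$ and $2r$ from $E$. This gives $\|\mathcal D(x'+ir)\|_p\le C$ for $x'$ in that interval.

Move horizontally to $x+ir$ and then vertically to $x+i\ell$. Lemma 3 yields $\|\mathcal D(x+i\ell)\|_p\le C(1+\log(r/\ell))$. Together with (12), this proves (10) for $|J|\le r_0$. Longer intervals can be subdivided. ∎

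**Lemma 5.** *For fixed $K>0$, with probability tending to 1, $|D_k|\le(\log N)^{1/4}$ for all $k$ with $\hat k\le(\log N)^K$.*

*Proof.* Put $n=\lceil(\log N)^{K+4}\rceil$. Starting from each edge, mark $2n$ consecutive subintervals of σ of μ-mass $1/N$. Each has length at least $cN^{-2/3}n^{-1/3}$ and lies within $CN^{-2/3}n^{2/3}$ of its edge. By (10), the average of $\mathcal D$ over each has $L^p$ norm $O(\log\log N)$. Taking $p$ large, all these averages are at most $(\log N)^{1/5}$ in absolute value, with probability tending to 1.

Work on this event and on $\Omega_0$, and let $\hat k\le(\log N)^K$. Then $NF(\lambda_k)$ is within $n$ of some $N_i$. If $NF(\lambda_k)>N-2$, then $D_k\ge-2$. Otherwise there is a marked interval to the right of $\lambda_k$ on which $NF\le NF(\lambda_k)+2$, and hence $\mathcal D\le D_k+2$. Thus $D_k\ge-(\log N)^{1/5}-2$. The upper bound follows in the same way, using an interval on the left. ∎

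## 4. Comparison of two log-gases

Write $\Delta(z)=\prod_{i<j}(z_j-z_i)_+$.

**Lemma 6.** *Let $B^\pm=\prod_k[a_k^\pm,b_k^\pm]$ be boxes in $\mathbb R^m$ with $a_k^-\le a_k^+$ and $b_k^-\le b_k^+$. Let $I$ be a set of indices such that $b_k^-\le a_k^+$ for $k\notin I$. Let $P^\pm$ be probability measures on $B^\pm$ with densities proportional to*
$$\Delta(z)^\beta\, e^{Q^\pm(z)}\prod_{k\notin I}g_k^\pm(z_k),$$
*where $Q^\pm$ are smooth and $g_k^\pm\ge0$ are continuous. Let $v$ satisfy $v'\le-\nu<0$ on an interval containing $[a_k^-,b_k^+]$ for all $k\in I$. Put*
$$Y^-=\max_{k\in I}\big(\partial_kQ^--v(z_k)\big)_+,\qquad Y^+=\max_{k\in I}\big(v(z_k)-\partial_kQ^+\big)_+ .$$
*Then there is a coupling $(z^-,z^+)$ of $P^-$ and $P^+$ with*
$$\big\|\max_k(z_k^--z_k^+)_+\big\|_2\le\nu^{-1}\big(\|Y^-\|_{L^2(P^-)}+\|Y^+\|_{L^2(P^+)}\big).$$

*Proof.* Replace $r_+^\beta$ by its convolution with a narrow Gaussian. By Prékopa's theorem this equals $e^{-\phi(r)}$ with $\phi$ smooth and convex. Approximate each $g_k^\pm$ uniformly by smooth positive functions. The densities converge uniformly, the boxes are compact, and $Y^\pm$ are continuous. By taking a weak limit of couplings, it suffices to treat the smoothed measures.

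Run their stationary Langevin diffusions, with normal reflection in $B^\pm$ and with the same Brownian motion. The drifts are the gradients of the log-densities. The difference $\xi=z^--z^+$ is continuous and of bounded variation.

Suppose $\xi_k>0$. Then $k\in I$, $z_k^->a_k^-$ and $z_k^+<b_k^+$. So reflection can only decrease $\xi_k$. Moreover
$$\partial_kQ^-(z^-)-\partial_kQ^+(z^+)\le-\nu\xi_k+Y,\qquad Y:=Y^-(z^-)+Y^+(z^+).$$

Let $r\ge2$. The interaction of a pair $i<j$ contributes to the derivative of $\frac1r\sum_k(\xi_k)_+^r$ the term
$$-\big((\xi_j)_+^{r-1}-(\xi_i)_+^{r-1}\big)\big(\phi'(z_j^--z_i^-)-\phi'(z_j^+-z_i^+)\big).$$
This is nonpositive, because both factors have the sign of $\xi_j-\xi_i$. By Hölder's inequality, the $\ell^r$ norm of $\xi_+$ satisfies
$$d|\xi_+|_r\le(-\nu|\xi_+|_r+m^{1/r}Y)\,dt$$
whenever it is nonzero. Integrating and letting $r\to\infty$ gives
$$|\xi_+(t)|_\infty\le e^{-\nu t}|\xi_+(0)|_\infty+\int_0^te^{-\nu(t-s)}Y(s)\,ds.$$
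Take $L^2$ norms, use stationarity, and pass to a subsequential weak limit as $t\to\infty$. ∎

Fix an even smooth function χ, equal to 1 on $[-\frac32,\frac32]$ and supported in $(-2,2)$. Given $n$, put $R=n^{1/100}$.

**Definition.** Let $A\ge1$. An *$(n,A)$-window* consists of random variables $x_k=(k+d_k)/n$, $|k|\le3n$, and a σ-field $\mathcal F$ for which the $x_k$ with $|k|>n$ are measurable. With $\mathcal G=\{\max_k|d_k|\le R\}$, we require three conditions.

**(W1)** $\mathbb P(\mathcal G^c)\le1/n$.

**(W2)** $\big\|\mathbf 1_{\mathcal G}\,n^{-1}\sum_{k\in J}d_k\big\|_2\le A(|J|/n)^{7/8}$ for every integer interval $J\subset[-2n,2n]$.

**(W3)** Given $\mathcal F$ and $\mathcal G$, the density of $(x_k)_{|k|\le n}$ on the box $\{|d_k|\le R\}$ is $\Delta(x_{-3n},\dots,x_{3n})^\beta$ times a positive smooth function. Where this density is positive, its logarithmic derivative in $x_k$ is
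$$\beta\Big(\sum_{j\ne k}\frac{\chi(x_j)}{x_k-x_j}-n\ \mathrm{p.v.}\!\!\int\frac{\chi(t)\,dt}{x_k-t}+b_k\Big),$$
and $b=\max_{|k|\le n}|b_k|$ satisfies $\|\mathbf 1_{\mathcal G}\,b\|_2\le A$.

The *reflection* $d_k\mapsto-d_{-k}$ of an $(n,A)$-window is again an $(n,A)$-window. Write $d^*=\max_{|k|\le n/2}d_k$.

**Proposition 7.** *There are $C_0,n_0\ge1$, depending only on β, with the following property. Let $n\ge n_0$, and let $(d,\mathcal F)$ and $(\tilde d,\tilde{\mathcal F})$ be $(n,A)$-windows. Then for $1\le M\le R$, $u\in\mathbb R$ and $\mathcal E\in\mathcal F$,*
$$\mathbb P\big(\{d^*\le u-C_0M\}\cap\mathcal E\big)\le\mathbb P(\tilde d^*\le u)\,\mathbb P(\mathcal E)+C_0A^2/M^2 .$$

*Proof.* Put
$$\delta=R^{-5},\qquad I=\{k:|k|\le(1-\delta)n\},\qquad w(s)=\mathrm{p.v.}\!\!\int_{-1}^1\frac{dt}{s-t}=\log\frac{1+s}{1-s}.$$
The conditional density in (W3) has the form $\Delta^\beta e^Q\prod_{k\notin I}g_k$ of Lemma 6. Here $g_k$ is the interaction of $x_k$ with the particles $x_j$, $|j|>n$. For $k\in I$ that interaction is smooth and positive on the box, and we include it in $Q$. For $k\in I$ we have $|x_k|\le1-\frac34\delta$ and
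$$\beta^{-1}\partial_kQ=-nw(x_k)+e(x_k)+b_k,\qquad e(s)=\sum_{|j|>n}\frac{\chi(x_j)}{s-x_j}-n\int_{|t|>1}\frac{\chi(t)\,dt}{s-t}.\tag{13}$$

*Step 1: the exterior force.* Define
$$S_\pm(\tau)=\frac1n\sum_{n<j\le n(1+\tau)}d_{\pm j},\qquad\Theta=\int_0^1\big(|S_+(\tau)|+|S_-(\tau)|\big)\tau^{-7/4}\,d\tau .$$
The variable Θ is $\mathcal F$-measurable, and (W2) gives $\|\mathbf 1_{\mathcal G}\Theta\|_2\le CA$. So $\mathcal H=\mathcal G\cap\{\Theta\le M\}$ satisfies
$$\mathbb P(\mathcal H^c)\le CA^2/M^2.\tag{14}$$

Let $r=1-|s|\ge\delta/2$ and $f(t)=\chi(t)/(s-t)$. For $t\ge1-R/n$ and $i\le2$ we have $|f^{(i)}(t)|\le C(r+|t-1|)^{-1-i}$. On $\mathcal G$, Taylor expansion and summation by parts give
$$\sum_{j>n}f(x_j)-n\int_1^\infty f=\frac1n\sum_{j>n}f'(j/n)d_j+O\Big(\frac1r+\frac{R^2}{nr^2}\Big)=-\int_0^1f''(1+\tau)S_+(\tau)\,d\tau+O(1/r).$$
Now use $(r+\tau)^{-3}\le r^{-5/4}\tau^{-7/4}$, and treat $j<-n$ in the same way. On $\mathcal H$ we obtain
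$$|e(s)|\le C_1M(1-|s|)^{-5/4}\qquad(|s|\le1-\delta/2).\tag{15}$$

*Step 2: the barrier.* Put
$$\psi(s)=(1+\delta+s)^{-1/4}+(1+\delta-s)^{-1/4},\qquad\Lambda(s)=\frac d{ds}\,\mathrm{p.v.}\!\!\int_{-1}^1\frac{\psi(t)\,dt}{s-t}.$$
For $s>0$ we have the classical integral
$$\mathrm{p.v.}\!\!\int_0^\infty\frac{t^{-1/4}}{s-t}\,dt=-\pi s^{-1/4},$$
whose derivative is $\frac\pi4s^{-5/4}$. Removing a part of the domain of integration that stays away from $s$ increases this derivative, since $\partial_s(s-t)^{-1}<0$. Apply this to both terms of ψ, after a translation and a reflection. For $|s|\le1-\delta/2$ we get
$$\Lambda(s)\ge\tfrac\pi4(1+\delta-|s|)^{-5/4}\ge\tfrac16(1-|s|)^{-5/4}.$$
With $M'=(6C_1+1)M$, (15) gives, on $\mathcal H$,
$$M'\Lambda(s)+e(s)\ge0\qquad(|s|\le1-\delta/2).\tag{16}$$

*Step 3: moving the particles.* Put $\Psi(s)=s+M'\psi(s)/n$ and $z_k^+=\Psi(x_k)$ for $|k|\le n$.

On $|s|\le1+\delta/2$, the function ψ and its first three derivatives are $O(\delta^{-4})$. On $|s|\le1-\delta/2$, the function $w$ and its first two derivatives are $O(\delta^{-2})$. In particular $\Psi'=1+o(1)$. Every $o(1)$ in this step is $O(R^2\delta^{-10}/n)=O(n^{-0.48})$, uniformly on $\mathcal G$.

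Write $f[s,t]=(f(s)-f(t))/(s-t)$. The density of $z^+$ again has the form in Lemma 6, with
$$Q^+(z^+)=Q(x)-\beta\sum_{i<j}\log\Psi[x_i,x_j]-\sum_k\log\Psi'(x_k),$$
where all indices lie in $[-n,n]$.

Let $k\in I$ and $s=x_k$. Since $|x_j-j/n|\le R/n$, a Riemann sum approximation gives
$$\sum_{j\ne k}\partial_s\log\Psi[s,x_j]=M'\int_{-1}^1\partial_s\psi[s,t]\,dt+o(1)=M'\big((\psi w)'(s)-\Lambda(s)\big)+o(1).$$
Taylor expansion gives
$$n\Psi'(s)\,w(\Psi(s))=nw(s)+M'(\psi w)'(s)+o(1).$$
Also $\Psi''/\Psi'=o(1)$. Combining these with (13),
$$\Psi'(s)\big(\beta^{-1}\partial_kQ^+(z^+)+nw(z_k^+)\big)=M'\Lambda(s)+e(s)+b_k+o(1).$$
Take $v=-\beta nw$, so that $v'\le-2\beta n$. By (16), on $\mathcal H$ we have $Y^+\le2\beta(b+1)$.

For the second window put $z_k^-=\tilde x_k-M'\psi(\tilde x_k)/n$. By reflection, $Y^-\le2\beta(\tilde b+1)$ on $\tilde{\mathcal H}$.

*Step 4: coupling.* The boxes of $z^-$ and $z^+$ are ordered as Lemma 6 requires. Indeed, for $k\notin I$ and $|s-k/n|\le R/n$ we have $\psi(s)\ge(3\delta)^{-1/4}\ge R$. So $z_k^-\le k/n\le z_k^+$ throughout the boxes for these $k$. For $k\in I$, both intervals lie in $[-1+\delta/2,1-\delta/2]$.

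For $|k|\le n/2$ we have ψ≤3 on the corresponding interval, so
$$\tilde d_k-d_k\le n(z_k^--z_k^+)+6M'.$$
Fix exterior data in $\mathcal H$ and $\tilde{\mathcal H}$, and apply Lemma 6 and Chebyshev's inequality. If $C_0M\ge6M'+M$, we get
$$\mathbb P(d^*\le u-C_0M\mid\mathcal F,\mathcal G)\le\mathbb P(\tilde d^*\le u\mid\tilde{\mathcal F},\tilde{\mathcal G})+\frac C{M^2}\Big(1+\mathbb E[b^2\mid\mathcal F,\mathcal G]+\mathbb E[\tilde b^2\mid\tilde{\mathcal F},\tilde{\mathcal G}]\Big).$$
Integrate this over $(\mathcal E\cap\mathcal H)\times\tilde{\mathcal H}$ with respect to the product measure. The claim follows from (W3) and (14). ∎

## 5. Both ensembles contain windows

We first give a convenient form of (W2). On $\mathcal G$ define $\bar d(s)=ns-k$ for $x_k\le s<x_{k+1}$. Then $\int_{x_k}^{x_{k+1}}\bar d=((d_{k+1}+1)^2-d_k^2)/2n$. Summing over $k$ gives
$$\frac1n\sum_{i<k\le j}d_k=\int_{i/n}^{j/n}\big(\bar d-\tfrac12\big)+O(R^2/n).$$
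For $|J|/n\le R^{-8}$, (W2) follows from $|d_k|\le R$. For longer intervals the error above is $O((|J|/n)^{7/8})$. Hence (W2) holds with constant $CA$ provided that
$$\Big\|\mathbf 1_{\mathcal G}\int_s^{s'}\bar d\Big\|_2\le A|s-s'|^{7/8}\qquad(|s|,|s'|\le5/2).\tag{17}$$

### The ensemble on the line

**Lemma 8.** *Fix θ>0. Suppose $\theta\hat k_0\le n\le\hat k_0/10$ and $n\ge(\log N)^{400}$. Then $d_k=D_{k_0+k}$, with $\mathcal F$ generated by $\{\lambda_j:|j-k_0|>n\}$, is an $(n,A)$-window. The constant $A$ depends only on $V$, β and θ.*

*Proof.* Since $R\ge(\log N)^4$, (W1) follows from (8).

Put $T(s)=F^{-1}((k_0+ns)/N)$ for $|s|\le4$, and let $\gamma=T(0)$ and $\kappa=\kappa(\gamma)$. The square-root form of ρ gives $\kappa\asymp(\hat k_0/N)^{2/3}$, so $\kappa\ge\kappa_*$. It also gives $T'\asymp\kappa$ and $|T^{(i)}|\le C_i\kappa$ for $i\ge1$.

On $\mathcal G$ we have $\lambda_{k_0+k}=T(x_k)$ and $\bar d(s)=\mathcal D(T(s))$. Change variables to $y=T(s)$ and integrate by parts. Then (10) bounds the left side of (17) by $C\tau\log(2+1/\tau)$, where $\tau=|s-s'|$. This proves (W2).

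The conditional density has the form required in (W3), because $T[s,t]$ is smooth and positive. On σ we have $V'(x)/2=\mathrm{p.v.}\int(x-y)^{-1}d\mu(y)$. So the logarithmic derivative at $x_k=s$, divided by β, is
$$\sum_{j\ne k_0+k}\frac{T'(s)}{T(s)-\lambda_j}-N\ \mathrm{p.v.}\!\!\int\frac{T'(s)\,d\mu(y)}{T(s)-y}+\frac{T''(s)}{\beta T'(s)}.$$
For $|s|\le5/4$ define
$$\Gamma_s(y)=\frac{T'(s)}{T(s)-y}-\frac{\chi(T^{-1}y)}{s-T^{-1}y},$$
where the second term is zero off $T([-2,2])$. At $y=T(t)$ this equals $\partial_s\log T[s,t]+(1-\chi(t))/(s-t)$. Thus $\Gamma_s$ is smooth and uniformly bounded, and
$$|\Gamma_s''(y)|\le C\kappa(\kappa+|y-\gamma|)^{-3}.$$

Since $N\,d\mu(y)=n\,dt$ under $y=T(t)$, we have $b_k=\operatorname{Fl}(\Gamma_{x_k})+O(1)$. Two integrations by parts give
$$\sup_s|\operatorname{Fl}(\Gamma_s)|\le C\int_{\mathbb R}\frac{\kappa}{(\kappa+|y-\gamma|)^3}\Big|\int_\gamma^y\mathcal D\Big|\,dy.$$
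By (11), the right side is bounded in $L^2$. ∎

### The circular ensemble

We need a labelled version of $\mathrm{C\beta E}_L$. On $\{y_1<\dots<y_L<y_1+L\}$ take the density proportional to
$$e^{-Z^2/2}\prod_{i<j}\Big|\sin\frac{\pi(y_i-y_j)}L\Big|^\beta,\qquad Z=\frac1L\sum_{k=1}^L(y_k-k).$$
Extend by $y_{k+L}=y_k+L$ and put $D_k^L=y_k-k$. The sequence $(D_k^L)$ is periodic and stationary in $k$, and $Z$ is standard Gaussian.

Shifting the labels by $j$ changes $Z$ by $j$. So the law of $\{e^{2\pi iy_k/L}\}$ has density proportional to $\sum_{j\in\mathbb Z}e^{-(Z+j)^2/2}$ with respect to $\mathrm{C\beta E}_L$. This density is bounded by an absolute constant, so tightness and moment bounds for $h$ carry over.

Direct summation gives
$$h(y)=y-k-Z-\tfrac12\qquad(y_k\le y<y_{k+1}).\tag{18}$$
Hence (I2) implies
$$\max_kD_k^L=m_L+O_{\mathbb P}(1).\tag{19}$$

**Lemma 9.** *Let $10n\le L\le n^2$. For every $k_0$, the variables $d_k=D^L_{k_0+k}$, with $\mathcal F$ generated by $\{y_{k_0+j}:n<j<L-n\}$, form an $(n,A)$-window with $A=C\sqrt{\log(L/n)}$.*

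*Proof.* By stationarity take $k_0=0$. Since $h(y)-y$ is nonincreasing, $\sup|h|\le1+\max_{y\in\mathbb Z}|h(y)|$. So (W1) follows from (18), the exponential moment in (I2), and a union bound.

The function $h$ has mean zero over a period. Its $m$-th Fourier coefficient has modulus $|\sum_kz_k^m|/(2\pi|m|)$. Under $\mathrm{C\beta E}_L$ these coefficients are orthogonal, by rotation invariance. Use (I3) for $|m|\le L/2$. For the other coefficients use Parseval's identity and the bound $\mathbb Eh(y)^2\le C(\log L)^2$, which follows from (I2). With $\tau=|s-s'|$ we get
$$\mathbb E\Big|\int_s^{s'}h(nt)\,dt\Big|^2\le C\sum_{m\ge1}\frac1m\min\Big(\tau,\frac L{nm}\Big)^2+C(\log L)^2\min\Big(\tau,\frac1n\Big)^2 .$$
The sum is at most $C\tau^2\log(2+L/(n\tau))$. The last term is at most $C\tau^{7/4}$, since $L\le n^2$. Therefore
$$\Big\|\int_s^{s'}h(nt)\,dt\Big\|_2\le C\sqrt{\log(L/n)}\,(\tau^{7/8}+\tau).\tag{20}$$
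As $\bar d(s)=h(ns)+Z+\frac12$, this proves (17).

The conditional density has the form required in (W3). Put $\ell=L/n$. For $|s|\le5/4$, let $\Gamma_s$ be the ℓ-periodic function given on $|t|\le\ell/2$ by
$$\Gamma_s(t)=\frac\pi\ell\cot\frac{\pi(s-t)}\ell-\frac{\chi(t)}{s-t}.$$
It is smooth and uniformly bounded, and $|\Gamma_s''(t)|\le C(1+|t|)^{-3}$ on $|t|\le\ell/2$. The principal value integral of the cotangent over a period vanishes. Hence
$$b_k=\sum_{j=1}^L\Gamma_{x_k}(y_j/n)-n\int_{-\ell/2}^{\ell/2}\Gamma_{x_k}+O(1+|Z|).$$
Integrating by parts twice, the first two terms equal
$$-\int_{-\ell/2}^{\ell/2}\Gamma_{x_k}''(t)\int_0^th(nt')\,dt'\,dt .$$
Now (20) gives the required bound on $b$. ∎

## 6. Proof of Theorem 1

We use the circular window with $L=10n$ as a reference. Put
$$p_n(u)=\mathbb P\Big(\max_{|k|\le n/2}D_k^{10n}>u\Big).$$
Ten translates of $\{|k|\le n/2\}$ cover a period. By (19) and stationarity, there is a constant $C_2$ with
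$$p_n(m_n-C_2)\ge1/20.\tag{21}$$

Consider $K$ windows in one of the two ensembles, with parameters $(n,A)$ and with centres at mutual distance at least $3n$ (modulo $L$ on the circle). We may assume that $A$ is at least the constant of the reference window. Let $d_1^*,\dots,d_K^*$ be their maxima. Each $d_i^*$ is measurable for the σ-field of every other window. Applying Proposition 7 to the windows one after another gives, for $1\le M\le R$,
$$\mathbb P\Big(\max_{i\le K}d_i^*\le u-C_0M\Big)\le(1-p_n(u))^K+C_0KA^2/M^2.\tag{22}$$

We treat $D_k$ in Steps 1–3. Reflecting the windows gives the same conclusions for $-D_k$.

**Step 1: lower bound.** Choose a nondegenerate closed interval $[a',b']\subset(a,b)$ containing none of the constants $N_i/N$. Fix $K$. For small enough θ>0 and $n=\lfloor\theta N\rfloor$, Lemma 8 provides $K$ windows as above inside $[a'N,b'N]$. Their constant $A$ does not depend on $N$. By (21) and (22),
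$$\mathbb P\Big(\max_{a'N\le k\le b'N}D_k\le m_n-C_2-C_0M\Big)\le(19/20)^K+C_0KA^2/M^2.$$
Choose first $K$ and then $M$ large. Since $m_N-m_n$ is bounded for fixed θ,
$$\lim_{t\to\infty}\limsup_{N\to\infty}\mathbb P\Big(\max_{a'N\le k\le b'N}D_k\le m_N-t\Big)=0.\tag{23}$$

**Step 2: a uniform upper tail.** We claim that every $(n,A)$-window satisfies
$$\mathbb P(d^*>m_n+t)\le CA^2t^{-3/2}\qquad(1\le t\le R).\tag{24}$$

Let $K\le R^{3/2}$ be an integer, larger than a suitable constant. Apply (22) to $K$ equally spaced windows in the circular ensemble with $L=10Kn$, and take $M=K^{2/3}$. By Lemma 9, $A^2\le C\log K$ for these windows, so the last term of (22) is at most $1/4$.

By (19) there is $C_3$ with $\mathbb P(\max_kD_k^L\le m_L+C_3)\ge3/4$ for all large $L$. For $u=m_L+C_3+C_0M$ we obtain $(1-p_n(u))^K\ge1/2$, and so $p_n(u)\le1/K$.

Since $m_L\le m_n+C\log K$, we have $u\le m_n+CK^{2/3}$. Hence $p_n(m_n+t)\le Ct^{-3/2}$ for $0<t\le R$.

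For a general window, (24) is trivial if $t<2C_0$. Otherwise apply Proposition 7 with the reference window first, the given window second, $\mathcal E$ the whole space, $u=m_n+t$ and $M=t/(2C_0)$. Taking complements,
$$\mathbb P(d^*>m_n+t)\le p_n(m_n+t/2)+CA^2/t^2.$$
This proves (24).

**Step 3: upper bound.** For each $j\ge0$ with $2^{-j}N\ge(\log N)^{401}$, put $n_j=\lfloor2^{-j}N/20\rfloor$. The set
$$\{k:\ 2^{-j-1}N<\hat k\le2^{-j}N\}$$
is covered by a bounded number of blocks $\{|k-k_0|\le n_j/2\}$ with centres $k_0$ in this set. Lemma 8 applies to all of them with θ=1/40.

We have $m_N-m_{n_j}\ge cj$. For fixed $t\ge1$ and large $N$, also $t+cj\le n_j^{1/100}$ for all these $j$. By (24), the probability that $D_k>m_N+t$ in one of the blocks is at most
$$C\sum_{j\ge0}(t+cj)^{-3/2}\le Ct^{-1/2}.$$
The remaining indices satisfy $\hat k\le(\log N)^{401}$ and are covered by Lemma 5. Thus
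$$\limsup_{N\to\infty}\mathbb P\Big(\max_{1\le k\le N}D_k>m_N+t\Big)\le Ct^{-1/2}.\tag{25}$$

We have $\sup\mathcal D=1+\max_kD_k$ and $\sup(-\mathcal D)=\max_k(-D_k)$. So (23), (25) and their reflected versions prove (1).

**Step 4: particle positions.** Put $W_k=N\rho(\gamma_k)(\lambda_k-\gamma_k)$. If $|D_k|<\hat k/2$, Taylor expansion of $F^{-1}$ at $k/N$ gives
$$W_k=D_k\big(1+O(|D_k|/\hat k)\big).$$
With probability tending to 1, we have $\max_k|D_k|\le C\log N$, the conclusion of Lemma 5 with $K=3$, and the conclusion of Theorem 2 with $t=C\log N$. On this event there are three cases for $k\in\mathcal K_N$.

- If $\hat k\ge(\log N)^3$, then $W_k=D_k+o(1)$ uniformly in $k$.
- If $\sqrt{\log N}\le\hat k<(\log N)^3$, then $|W_k|\le C(\log N)^{1/4}$.
- If $\hat k<\sqrt{\log N}$, then $k$ is within $\sqrt{\log N}$ of 0 or $N$. Both $\lambda_k$ and $\gamma_k$ lie within $C(\log N/N)^{2/3}$ of the corresponding extreme edge, and $N\rho(\gamma_k)\le CN^{2/3}(\log N)^{1/6}$. So $|W_k|\le C(\log N)^{5/6}$.

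The last two cases contribute $o(m_N)$, and all indices in (23) belong to the first case. Therefore (2) follows from (23), (25) and their reflected versions. ∎
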